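\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Large data scattering at almost critical regularity]{Large data scattering at almost critical regularity for defocusing Schr\"odinger equations on $\R$ and $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 35Q55, 35B40}

\begin{document}

\begin{abstract}
We study the defocusing equation
\[(i\partial_t+\Delta)u=|u|^{2k}u\]
on $\R$ for integers $k\ge3$ and on $\R^3$ for $k=1$. We prove global well-posedness and scattering for data of any size in $H^s$, for every $s$ above the scaling exponent and with no symmetry assumption. The result holds in a larger space, which differs from the critical Sobolev space by a sub-polynomial weight. The main tool is a local energy estimate whose weight is the primitive of the low frequency energy density.
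\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the long time behaviour of solutions to
\begin{equation}\label{nls}
\left\{\begin{array}{l}(i\partial_t+\Delta)u=F(u)=|u|^{2k}u,\qquad u\colon\R\times\R^d\to\mathbb C\\[3pt]u(0)=u_0\end{array}\right.
\end{equation}
where either $d=1$ and $k\ge3$ is an integer, or $d=3$ and $k=1$. Together with $d=2$, $k\ge2$, these are all the polynomial cases in which the scaling exponent $s_c=\frac d2-\frac1k$ lies strictly between the regularities of the conserved mass $\|u\|_{L^2}^2$ and the conserved energy
\[
E(u)=\int|\nabla u|^2+\tfrac1{k+1}|u|^{2k+2}\,dx.
\]

The problem is locally well-posed in $H^s$ for $s\ge s_c$ \cite{CW} and ill-posed for $s<s_c$ \cite{CCT}. Solutions with data in $H^1$ are global and scatter \cite{GV,N}. It has long been expected that the same is true for $s_c\le s<1$, where no conservation law controls the norm.

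On the line, the best previous result is that of Colliander-Holmer-Visan-Zhang \cite{CHVZ}, who proved global existence and scattering for $s>\frac{8k-16}{9k-14}$. For $k=3$ this reads $s>\frac8{13}$, whereas $s_c=\frac16$. On $\R^3$, Bourgain \cite{B} first went below the energy space. Scattering was obtained for $s>\frac45$ by Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT}, and the threshold was lowered to $\frac57$ by Dodson \cite{D1} and to about $\frac23$ by Su \cite{Su}. Dodson \cite{D2} reached $s>s_c$ for radial data when $d=2,3$. Kenig-Merle \cite{KM} proved scattering on $\R^3$ assuming that the $\dot H^{1/2}$ norm stays bounded. Very recently the range $s>s_c$ was obtained on $\R^2$ in \cite{P}, by controlling a modified energy on polynomially long intervals.

Our approach has a parallel in the treatment of large data for KdV-type equations by Harrop-Griffiths \cite{HG}. There the data are rescaled until the high frequencies are small. The low frequencies then give a coefficient that is not perturbative, but is integrable along rays as in Mizohata's condition \cite{Mz}. A weight built from the primitive of this coefficient restores the local energy estimates. In \cite{HG} the low frequencies are frozen at $t=0$, which we cannot do on an unbounded time interval. However, their energy density is integrable and is transported slowly, so its primitive can serve as a time dependent weight for all time.

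For a constant $A>0$ we set
\[
\omega(N)=e^{A\sqrt{\log N}},\qquad\|f\|_{\cH}=\|\langle\xi\rangle^{s_c}\omega(\langle\xi\rangle)\hat f\|_{L^2}.
\]
Then $H^s\subset\cH\subset H^{s_c}$ for every $s>s_c$. We also set
\[
X=L^{(d+2)k}_{t,x},\qquad Y=L^\infty_tL^2_x\cap L^{2(d+2)/d}_{t,x}.
\]

\begin{theorem}\label{main}
There exists $A=A(k)$ such that \eqref{nls} is globally well-posed in $\cH$. The solution satisfies
\[
\|u\|_{L^\infty_t\cH}+\|u\|_X\le C(\|u_0\|_{\cH}),
\]
and $e^{-it\Delta}u(t)$ converges in $\cH$ as $t\to\pm\infty$. The same statements hold with $\cH$ replaced by $H^s$, for every $s_c<s<1$.
\end{theorem}

By global well-posedness we mean that there is a unique solution in $C(\R,\cH)\cap X\cap Y$ and that the map $u_0\mapsto u$ is continuous from $\cH$ to $L^\infty_t\cH$.

The proof runs as follows. As in the $I$-method \cite{CKSTT}, we aim to show that the energy of the frequencies below $N$ is almost conserved. After rescaling frequency $N$ to $1$, this energy has a small size $\eta$. Let $R_N$ be the space-time $L^1$ norm of the errors in the local conservation laws at this scale. The weight above and the interaction Morawetz inequalities give bilinear estimates in terms of these errors, and the bilinear estimates bound the errors in return. This gives, roughly,
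\[
R_N\lesssim\eta\,(\eta+R_{cN})
\]
with a constant independent of the time interval and, up to a logarithm, of the mass. We can iterate this about $\log(1/\eta)$ times. The resulting gain absorbs the powers of $N$ lost in the Morawetz estimate for the low frequencies.

The case $d=1$ is the harder one, because the energy density controls the derivative of the potential $|u|^{2k}$ but not the potential itself. We deal with this by using cancellations in the errors and a normal form correction in the sense of Shatah \cite{Sh}.

The induction on frequency is modelled on Dodson's long time Strichartz estimates \cite{D2}. Bilinear estimates were derived from local conservation laws by Planchon-Vega \cite{PV} and Colliander-Grillakis-Tzirakis \cite{CGT}. Their use in a bootstrap, uniformly over translations, follows Ifrim-Tataru \cite{IT}.

Section 2 fixes notation and records some standard estimates. Section 3 describes the rescaled solutions and states the recursive bound. Section 4 contains the linear estimates, Section 5 proves the recursive bound, and Section 6 proves Theorem \ref{main}.

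\begin{remark}
We do not reach the critical space. The iteration gains a factor $\exp(-c\log^2(1/\eta))$, which has to beat a power of $N$. This is the reason for the weight $\omega$.

For $d=3$ the results quoted above are the ones known to us. The range $s>\frac12$ may have been obtained independently in very recent work, and we make no claim of priority for that range.
\end{remark}

\section{Spaces}

\subsection{Definitions}

Fix a smooth radial $m\colon\R^d\to[0,1]$ with $m=1$ for $|\xi|\le1$ and $m=0$ for $|\xi|\ge2$. For $N\in2^{\mathbb Z}$ let
\[
f_{\le N}=m(D/N)f,\qquad f_N=f_{\le N}-f_{\le N/2},\qquad f_{>N}=f-f_{\le N}.
\]
The spectrum of a function is the support of its spatial Fourier transform. We write $f^y=f(\cdot+y)$, $\cL=i\partial_t+\Delta$ and $q=2k+2$, and we fix a dyadic number $\gamma\le\frac1{128k}$. Unless indicated otherwise, $L^p$ means $L^p_{t,x}$ and implicit constants depend only on $k$.

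A linear or multilinear Fourier multiplier with symbol in $C^\infty_c$ is an average of (products of) translations against an integrable kernel. An estimate that is uniform over translations of its factors therefore remains true when such multipliers are inserted. Also, a product of $l$ translates of $|f|$ is at most the mean of their $l$-th powers. We use these two facts without comment.

\subsection{Estimates}

\begin{lemma}\label{stab}
Let $u,\tilde u\in C_tL^2_x\cap Y$ solve the equation in \eqref{nls} on an interval containing $0$, with $X$ norms at most $K$. Then
\[
\|u-\tilde u\|_Y\le C(K)\|u(0)-\tilde u(0)\|_{L^2_x}.
\]
If the interval is $\R$, then $e^{-it\Delta}u(t)$ converges in $L^2_x$ as $t\to\pm\infty$.
\end{lemma}
\begin{proof}
By H\"older's inequality,
\[
\|F(u)-F(\tilde u)\|_{L^{2(d+2)/(d+4)}}\lesssim(\|u\|_X+\|\tilde u\|_X)^{2k}\|u-\tilde u\|_Y.
\]
Split the interval into $C(K)$ pieces on which the $X$ norms are small and apply the Strichartz estimates. The case $\tilde u=0$ shows that $F(u)\in L^{2(d+2)/(d+4)}$, which gives the convergence.
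\end{proof}

As $0<s_c<1$ and $\omega$ is slowly varying, Plancherel's theorem gives
\begin{equation}\label{diff}
\|f\|_\cH^2\sim_A\|f\|_{L^2_x}^2+\int_{|y|<1}\|f^y-f\|_{L^2_x}^2\frac{\omega(1/|y|)^2}{|y|^{d+2s_c}}\,dy.
\end{equation}
For $0<s<1$ the $H^s$ norm has the same description with the weight $|y|^{-d-2s}$.

Sobolev embedding and interpolation give $\|f\|_{L^q_x}^q\lesssim\|\nabla f\|_{L^2_x}^2\|f\|_{\dot H^{s_c}}^{2k}$. Hence, for $N\ge1$,
\begin{equation}\label{data}
N^{2s_c-2}\big(E(f_{\le N})+\|f\|_{L^2_x}^2\big)\le C(A,\|f\|_\cH)\,\omega(N)^{-2}.
\end{equation}

\section{Scaling}

In Sections 3--5, $u$ is a solution of \eqref{nls} with data in $H^\infty$, restricted to a compact interval $[0,T]$. No constant depends on $T$. For dyadic $N$ we set
\[
u^{(N)}(t,x)=N^{-1/k}u(N^{-2}t,N^{-1}x).
\]
This is a solution on $[0,N^2T]$, and its space-time norms are taken over that interval. We have $(u^{(N)})^{(M)}=u^{(NM)}$ and $(u_N)^{(N)}=(u^{(N)})_1$. With $\theta=d+2-\frac qk\in(0,1]$,
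\begin{equation}\label{scal}
\|u^{(N)}\|_{L^2_x}=N^{s_c}\|u\|_{L^2_x},\qquad\|u^{(N)}\|_{L^q}^q=N^\theta\|u\|_{L^q}^q,\qquad\|u^{(N)}\|_X=\|u\|_X.
\end{equation}
From now on $N\ge4$ and $U=u^{(N)}$.

The low frequency component $v=U_{\le1}$ solves
\[
\cL v=F(v)+h,\qquad h=F(U)_{\le1}-F(v).
\]
Note that $h$ vanishes when the spectrum of $U$ lies in $|\xi|\le\frac1{2k+1}$. Let $\alpha=0$ if $d=1$ and $\alpha=N^{-1}$ if $d=3$, and put
\[
g=\Big(\nabla v,\ \frac{v^{k+1}}{\sqrt{k+1}},\ \alpha v\Big),\qquad e=|g|^2.
\]
Since $\overline{F(v)}\nabla v=\frac1{k+1}\overline{v^{k+1}}\nabla(v^{k+1})$, the local conservation laws for energy and mass combine to give
\begin{equation}\label{elaw}
\partial_te+\nabla\cdot j=r,\qquad j_l=2\im(\bar g\cdot\partial_lg),
\end{equation}
\[
r=2\im\big(\nabla\bar v\cdot\nabla h+\overline{F(v)}h+\alpha^2\bar vh\big).
\]
We define
\[
\epsilon_N=\sup_t\int e\,dx,\qquad\cE_N=\sup_{M\ge N}\epsilon_M\log M.
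\]
In the original variables $\int e\,dx$ is $N^{2s_c-2}$ times the energy of $u_{\le N}$, to which the mass of $u_{\le N}$ is added if $d=3$. Consequently
\begin{equation}\label{down}
\epsilon_M\lesssim(N/M)^2\epsilon_N\qquad\text{for }M\le N.
\end{equation}

Next we turn to the high frequencies. Using a real partition of unity, write $m(\xi)-m(2\xi)$ as a finite sum of functions $\chi=\tilde\chi\cdot(m(\xi)-m(2\xi))$. Here each $\tilde\chi$ is supported in a ball of diameter $\frac18$ that meets $\{\frac12\le|\xi|\le2\}$. For each $\chi$ we define
\[
w=\chi(D)U\quad(d=3),\qquad w=\chi(D)U-\tfrac12Vb\quad(d=1),
\]
where
\[
V=k\,U_{\le\gamma}^{k+1}\,\overline{U_{\le\gamma}}^{\,k-1},\qquad b=\partial_x^{-2}\chi(D)\bar U.
\]
Let $G=\cL w$. For $d=3$ we have $G=\chi(D)F(U)$. For $d=1$, the identity $\cL\bar U=2\bar U_{xx}-\overline{F(U)}$ gives
\begin{equation}\label{G}
G=\chi(D)F(U)-V\chi(D)\bar U-\tfrac12(\cL V)b-V_xb_x+\tfrac12V\partial_x^{-2}\chi(D)\overline{F(U)}.
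\end{equation}
By the equation for $U_{\le\gamma}$, each term of $\cL V$ is of one of two types, up to conjugating factors:
\begin{itemize}
\item a product of $2k$ factors $U_{\le\gamma}$, at least one of them differentiated;
\item a product of $2k-1$ factors $U_{\le\gamma}$ with $F(U)_{\le\gamma}$.
\end{itemize}
In both dimensions $w$ has spectrum in a half-space $\{\pm\xi_l\ge\frac18\}$. When $d=1$, all terms of $w$ and $G$ have spectrum in a single interval of length $\frac14$ not containing $0$. By Bernstein's inequality, if $\cE_N\le1$ then
\begin{equation}\label{basic}
\|U_{\le2}\|_{L^\infty}\lesssim\cE_N^{1/q},\qquad\|U_1\|^2_{L^\infty_tL^2_x}+\|w\|^2_{L^\infty_tH^1_x}\lesssim\frac{\cE_N}{\log N}.
\end{equation}

To a pair $(w,G)$ we associate the mass and momentum errors
\begin{equation}\label{munu}
\mu=2\im(\bar wG),\qquad\nu=2\re(\bar G\nabla w-\bar w\nabla G).
\end{equation}
The total error at scale $N$ is
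\[
R_N=\|r_{\le\gamma}\|_{L^1}+\sum_\chi\big(\|\mu\|_{L^1}+\|\nu\|_{L^1}\big),\qquad R_N^*=\sup_{M\ge N}R_M.
\]
By \eqref{elaw}, $\int e\,dx$ varies by at most $R_N$ over the whole time interval.

\begin{lemma}\label{crude}
If $\cE_N\le1$ then
\[
\|h\|_{L^{q'}}\lesssim\|U\|_{L^q}^{q-2}\|U_{>\gamma}\|_{L^q},\qquad R_N\lesssim\|U\|_{L^q}^{q-1}\|U_{>\gamma}\|_{L^q}.
\]
In particular $R_N^*<\infty$.
\end{lemma}
\begin{proof}
The first bound holds because $h$ vanishes when $U$ is replaced by $U_{\le\gamma}$. By \eqref{basic} we also have
\[
\|v\|_{L^q}+\|F(v)\|_{L^q}\lesssim\|U\|_{L^q},\quad\|w\|_{L^q}\lesssim\|U_{>\gamma}\|_{L^q},\quad\|G\|_{L^{q'}}\lesssim\|U\|_{L^q}^{q-1}.
\]
These functions and $h$ have bounded spectrum, so their gradients obey the same bounds. The second estimate follows from H\"older's inequality. Finally, $\|u_{>\gamma M}\|_{L^q}$ decays faster than any power of $M$ because $u$ is smooth.
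\end{proof}

The following recursive bound is the heart of the argument.

\begin{proposition}\label{key}
There is a dyadic constant $c=c(k)\le\gamma$ with the following property. If $cN\ge4$ and $\cE_{cN}\le c$, then
\[
R_N+\|U_1\|_{L^q}^q\lesssim\cD:=\cE_{cN}\big(\cE_{cN}+R^*_{cN}\big).
\]
\end{proposition}

\section{Linear Estimates}

We first recall the interaction Morawetz inequalities of \cite{CKSTT,CGT,PV}, in the form that we need.

\begin{lemma}\label{mor}
Let $\beta\in\{0,1\}$ and let $w_1,w_2$ be smooth solutions of $\cL w_i=\beta F(w_i)+G_i$. Define $\mu_i,\nu_i$ from $(w_i,G_i)$ by \eqref{munu}. Suppose that $\|w_i\|_{L^\infty_tH^1_x}\le a$ and $\|\mu_i\|_{L^1}+\|\nu_i\|_{L^1}\le B$. Then
\begin{align*}
\|w_1\|_{L^4}^4&\lesssim a^2(a^2+B)&&\text{if }d=3,\\
\|\partial_x(w_1\bar w_2)\|_{L^2}^2&\lesssim a^2(a^2+B)&&\text{if }d=1.
\end{align*}
\end{lemma}
\begin{proof}
The densities $\rho=|w|^2$ and $p=2\im(\bar w\nabla w)$ satisfy $\partial_t\rho+\nabla\cdot p=\mu$ and $\partial_tp_l+\partial_n\Pi_{ln}=\nu_l$, where
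\[
\Pi_{ln}=4\re(\partial_l\bar w\,\partial_nw)+\delta_{ln}\big(\tfrac{2k\beta}{k+1}\rho^{k+1}-\Delta\rho\big).
\]
Each functional below is $O(a^4)$, and the errors $\mu,\nu$ change it by $O(a^2B)$ in total. We list the remaining terms in its time derivative.

For $d=1$ we use $\iint_{x>y}\big(p_1(x)\rho_2(y)-\rho_1(x)p_2(y)\big)\,dx\,dy$ and obtain
\[
\int\big(\Pi_1\rho_2+\rho_1\Pi_2-2p_1p_2\big)\,dx\ge4\int|\partial_x(w_1\bar w_2)|^2\,dx.
\]
For $d=3$ we use $\iint\nabla\zeta(x-y)\cdot p(x)\rho(y)\,dx\,dy$ with $\zeta(x)=|x|$ and obtain
\[
\iint\partial_l\partial_n\zeta(x-y)\big(\Pi_{ln}(x)\rho(y)-p_l(x)p_n(y)\big)\,dx\,dy\ge8\pi\int\rho^2\,dx.
\]
Here we used $-\Delta^2\zeta=8\pi\delta$, the convexity of $\zeta$, and Cauchy-Schwarz after symmetrizing in $x$ and $y$.
\end{proof}

For $d=1$ we will combine this with the Gagliardo-Nirenberg inequality
\begin{equation}\label{GN}
\|w\|_{L^8}^8\lesssim\|w\|_{L^\infty_tL^2_x}^4\|\partial_x|w|^2\|_{L^2}^2.
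\end{equation}

We now prove the local energy estimate. Given a direction $x_l$, let $f^\flat(t,x_l)$ be the integral of $f$ over the other spatial variables. If $d=1$ then $f^\flat=f$.

\begin{proposition}\label{le}
Let $M\ge1/\gamma$ and let $W$ be smooth with spectrum in $\{\pm\xi_l\ge M/8\}$. Put $\mu[W]=2\im(\bar W\cL W)$. Then
\[
M\int e^\flat|W|^2\,dx\,dt\lesssim(\epsilon_N+R_N)\|W\|_{L^\infty_tL^2_x}^2+\epsilon_N\|\mu[W]\|_{L^1}.
\]
\end{proposition}
\begin{proof}
Take a nonzero Schwartz function $\psi\ge0$ on $\R$ with spectrum in $[-\gamma,\gamma]$, and let $\kappa=\psi*\langle\cdot\rangle^{-2}$. Then $\kappa\in L^1$, $\kappa\gtrsim\langle\cdot\rangle^{-2}$ and $\kappa*r^\flat=\kappa*(r_{\le\gamma})^\flat$. Our weight is
\[
\phi(t,x_l)=\int_{-\infty}^{x_l}(\kappa*e^\flat)(t,y)\,dy,\qquad0\le\phi\lesssim\epsilon_N.
\]
For $y\in\R^d$ let $z_y(x)=\overline{g(x-y)}\,W(x)$. The form of the flux in \eqref{elaw} gives
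\[
2\im(\bar z_y\cdot\partial_lz_y)=2e(x-y)\im(\bar W\partial_lW)-j_l(x-y)|W|^2.
\]
It follows that
\begin{align*}
\frac d{dt}\int\phi|W|^2dx&=\int_{\R^d}\kappa(y_l)\Big(2\im\int\bar z_y\cdot\partial_lz_y\,dx\Big)dy\\
&\quad+\int\Big(\int_{-\infty}^{x_l}\kappa*r^\flat\Big)|W|^2dx+\int\phi\,\mu[W]\,dx.
\end{align*}
The spectrum of $g$ lies in $|\xi|\le2k+2$, so that of $z_y$ lies in $\{\pm\xi_l\ge M/16\}$. By Plancherel's theorem the first term on the right has a fixed sign, and its modulus is at least $\frac M8\int(\kappa*e^\flat)|W|^2dx$.

Moreover $g=K*g$ in the variable $x_l$ for a fixed Schwartz function $K$. By Cauchy-Schwarz this gives $e^\flat\lesssim\kappa*e^\flat$. The estimate follows by integrating in time.
\end{proof}

We apply this to the waves of Section 3. Given $w$ built from $U^{(M)}$, let $W(t,x)=M^{1/k}w(M^2t,Mx)$. For $M\ge1$ and $\cE_N\le1$, scaling and \eqref{basic} give
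\[
\|W\|_{L^\infty_tL^2_x}^2\lesssim M^{-2s_c}\frac{\cE_N}{\log N},\qquad\|\mu[W]\|_{L^1}\le M^{-2s_c}R_N^*.
\]
Hence for $M\ge1/\gamma$, uniformly in $y$,
\begin{equation}\label{leW}
\int e^\flat|W^y|^2\,dx\,dt\lesssim M^{-1-2s_c}\,\frac{\cE_N(\cE_N+R_N^*)}{\log N}.
\end{equation}

\section{Nonlinear Estimates}

In this section we prove Proposition \ref{key}. The argument uses the solutions $u^{(\lambda N)}$ for $\lambda$ bounded below by a constant depending only on $k$, and we take $c$ smaller than this constant. Since $\cE_N$ and $R_N^*$ are nonincreasing, every bound by $\cD$ proved for $U$ also holds for $U^{(M)}$, $M\ge1$, with the same $\cD$.

\subsection{Three dimensions}

Here $k=1$ and $q=4$. Lemma \ref{mor} with $\beta=0$, applied to each $w$, gives $\|U_1\|_{L^4}^4\lesssim\cD$. Rescaling and summing,
\begin{equation}\label{L4}
\|U_{>\gamma}\|_{L^4}\lesssim\sum_{M>\gamma}M^{-1/4}\cD^{1/4}\lesssim\cD^{1/4}.
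\end{equation}
On each plane where $x_l$ is constant, Cauchy-Schwarz in the Fourier variables $\xi'\in\R^2$ gives
\[
|v|^2\lesssim e^\flat\int_{|\xi'|\le2}\frac{d\xi'}{N^{-2}+|\xi'|^2}\lesssim e^\flat\log N.
\]
We combine this with \eqref{leW} for the solution $u^{(\gamma N)}$ and $M=1/\gamma$. This shows that $\|U_{\le\gamma}^yU_1\|_{L^2}^2\lesssim\cD$. Together with \eqref{L4} we get $\|U^yU_1\|_{L^2}^2\lesssim\cD$. Rescaling and summing once more,
\begin{equation}\label{Q}
\sup_y\|U^yU_{>\gamma}\|_{L^2}\lesssim\sum_{M>\gamma}M^{-1/2}\cD^{1/2}\lesssim\cD^{1/2}.
\end{equation}
So a product of four translates of $U$ is $O(\cD)$ in $L^1$ whenever two of the factors are replaced by $U_{>\gamma}$.

This applies to $\mu$ and $\nu$, because $w=\chi(D)U_{>\gamma}$ and $G=\chi(D)(F(U)-F(U_{\le\gamma}))$.

For $r$ we substitute $U=U_{\le\gamma}+U_{>\gamma}$ and expand in powers of $U_{>\gamma}$. The term of degree zero vanishes. In the linear term, write
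\[
U_{>\gamma}=(U_{\le1/8}-U_{\le\gamma})+U_{>1/8}.
\]
The first piece contributes nothing, as $h$ vanishes on functions with spectrum in $|\xi|\le\frac13$. The contribution of the second has spectrum in $|\xi|\ge\frac18-10\gamma>2\gamma$, so it does not appear in $r_{\le\gamma}$.

All remaining terms have two factors $U_{>\gamma}$, and the quartic ones are bounded by \eqref{Q}. In $\overline{F(v)}h$ at least one such factor comes from $h$. We may therefore place two factors of $F(v)$ in $L^\infty$ and again use \eqref{Q}. This proves Proposition \ref{key} for $d=3$.

\subsection{One dimension}

We begin with the bilinear estimates.

\begin{lemma}\label{bil}
Let $\lambda,\lambda'$ be fixed dyadic numbers. The following hold uniformly in $y$ and $M\ge\lambda/\gamma$, with constants (including $c$) depending on $\lambda,\lambda'$:
\begin{align}
\big\|\big(|\partial_xU_{\le\lambda}|+|U_{\le\lambda}|^{k+1}\big)^y\,U_M\big\|_{L^2}^2&\lesssim M^{-1-2s_c}\cD,\label{B1}\\
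\|\partial_x(U_\lambda^y\,\overline{U_{\lambda'}})\|_{L^2}^2+\|U_\lambda\|_{L^8}^8&\lesssim\cD,\label{B2}\\
\big\||U_{\le\lambda}^y|^{2k-1}U_{\lambda'}\big\|_{L^2}^2&\lesssim\cD.\label{B3}
\end{align}
\end{lemma}
\begin{proof}
For any $M$, write $U_M=\sum_\chi(W+Z)$. Here $W$ and $Z$ are obtained from the functions $w$ and $\frac12Vb$ of $U^{(M)}$ by undoing the scaling.

In \eqref{B1} we may rescale so that $\lambda=1$. By \eqref{basic}, $|Z|$ is bounded by $\cE_N^{2k/q}$ times an average of translates of $|U_M|$. So \eqref{leW} gives
\[
\sup_y\|g^yU_M\|_{L^2}\lesssim M^{-\frac12-s_c}\cD^{\frac12}+\cE_N^{2k/q}\sup_y\|g^yU_M\|_{L^2}.
\]
The last term is finite and can be absorbed.

For \eqref{B2} we decompose both $U_\lambda$ and $U_{\lambda'}$ in this way. The products of two $W$'s are bounded by Lemma \ref{mor} with $\beta=0$. Since $2k\ge k+1$, the estimate \eqref{B1} with $(\lambda,M)$ replaced by $(\gamma\lambda,\lambda)$ gives $\|Z\|_{L^2}^2\lesssim\cD$, and likewise for $\lambda'$. All of these functions are bounded and have bounded spectrum, so the products containing a $Z$ are acceptable. The $L^8$ bound then follows from \eqref{GN}.

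For \eqref{B3} we may assume $\lambda\ge\gamma\lambda'$. We write $U_{\le\lambda}$ as $U_{\le\gamma\lambda'}$ plus finitely many dyadic pieces. For $U_{\le\gamma\lambda'}$ we use \eqref{B1} and $2k-1\ge k+1$. For the other pieces we use H\"older's inequality in $L^{4k}$ and the $L^8$ bound.
\end{proof}

As $q\ge8$, \eqref{B2} and \eqref{basic} give $\|U_1\|_{L^q}^q\lesssim\cD$. It remains to estimate $R_N$.

For even $n$ and $\sigma\in C_c^\infty(\R^n)$, let $T_\sigma[U]$ be the multilinear multiplier with symbol $\sigma$ acting on $(U,\bar U,\dots,U,\bar U)$. We let $\xi_j$ denote the frequency of the $j$-th copy of $U$ before conjugation, so the output frequency is $\xi_1-\xi_2+\dots-\xi_n$.

\begin{lemma}\label{symb}
In the following, the constants (including $c$) depend on $\sigma$.

a) If $n\ge4k$ and every point of $\operatorname{supp}\sigma$ has at least two nonzero coordinates, then $\|T_\sigma[U]\|_{L^1}\lesssim\cD$.

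b) Let $n=2k+2$ and let $\sigma$ be real. Suppose that
\begin{equation}\label{supp}
|\xi_1-\xi_2+\dots-\xi_n|<\max_j|\xi_j|\qquad\text{on }\operatorname{supp}\sigma.
\end{equation}
Suppose also that, for every constant $a\in\mathbb C$, the part of $\im T_\sigma[a+f]$ that is quadratic in $f,\bar f$ vanishes. Then $\|\im T_\sigma[U]\|_{L^1}\lesssim\cD$.
\end{lemma}
\begin{proof}
By compactness and a partition of unity, it suffices to localize the symbol to a small neighbourhood of a point $\xi^0$ of its support. Let $H=\{j:\xi^0_j\ne0\}$. We call the factors with $j\in H$ high and the others low.

Each high factor is an average of translates of finitely many dyadic pieces $U_{\lambda'}$. If the neighbourhood is small enough, each low factor is an average of translates of $U_{\le\lambda}$, with $\lambda\le\gamma\lambda'$ for all these $\lambda'$. By \eqref{B3}, any product of $2k$ factors that includes a high one is $O(\cD^{1/2})$ in $L^2$. Part (a) follows by forming two such products and placing the other factors in $L^\infty$.

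For (b), let $\xi^*=(\xi_2,\xi_1,\xi_4,\xi_3,\dots)$. Then $\im T_\sigma=T_\tau$, where $\tau$ is the average of $\frac1{2i}(\sigma(\xi)-\sigma(\xi^*))$ over permutations of the odd indices and of the even indices. The condition \eqref{supp} holds on $\operatorname{supp}\tau$, and $\tau(\xi^*)=-\tau(\xi)$. Varying the phase of $a$ and polarizing in $f$, we see that $\tau$ vanishes whenever at most two coordinates are nonzero.

We localize $\tau$ as above. By \eqref{supp} we have $|H|\ge2$. It is enough to find two factors whose product is $O(\cD^{1/2})$ in $L^2$, with a high factor among the remaining $2k$.

\textbf{Two high factors.} If $|H|=2$, Taylor's formula gives $\tau=\sum_{j\notin H}\xi_j\tau_j$ with $\tau_j$ smooth. So one low factor is differentiated, and we pair it with a high factor using \eqref{B1}.

\textbf{Separated high factors.} Suppose $|H|\ge3$ and $\xi_i^0\ne\xi_j^0$ for some $i,j\in H$. The product of the $i$-th copy of $U$ with the conjugate of the $j$-th has spectrum away from $0$. Its $L^2$ norm is thus controlled by that of its derivative, and \eqref{B2} applies.

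\textbf{Parallel high factors.} Suppose $|H|\ge3$ and the $\xi_j^0$ with $j\in H$ are all equal. By \eqref{supp}, $H$ contains equally many odd and even indices. At any point of the line spanned by $\xi^0$, we can therefore obtain $\xi^*$ from $\xi$ by permuting odd and even indices separately. So $\tau=-\tau=0$ on this line, and Taylor's formula gives
\[
\tau=\sum_{j\notin H}\xi_j\tau_j+\sum_{\substack{i,j\in H\\i\text{ odd},\ j\text{ even}}}(\xi_i-\xi_j)\tau_{ij}.
\]
We use \eqref{B1} for the first sum. In the second sum the multiplier $\xi_i-\xi_j$ differentiates the product of two high factors, and we use \eqref{B2}.
\end{proof}

In each of $r$, $\mu$ and $\nu$, the expression $F(U)$ occurs at most once per term, through $h$ or \eqref{G}. It is always under a multiplier $\psi(D)$ with $\psi$ smooth and supported in $[-2,2]$. We split
\[
F(U)=F(U_{\le2/\gamma})+\sum_{M>2/\gamma}F_M,\qquad F_M=F(U_{\le M})-F(U_{\le M/2}).
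\]

\textbf{The terms $F_M$.} In these terms $\psi(D)F_M$ or its conjugate is multiplied by bounded functions and by one of $v_x$, $F(v)$, $w$, $w_x$, or their conjugates. Each of the latter is dominated by an average of translates of $|\partial_xU_{\le2}|+|U_{\le2}|^{k+1}$.

Now $F_M$ is a sum of products of $U_M$ with $2k$ factors $U_{\le M}$ or $U_{\le M/2}$, up to conjugation. If all of these $2k$ factors are replaced by $U_{\le\gamma M}$, then $\psi(D)$ annihilates the product. We may thus assume that one of them is $U_{M'}$ with $\gamma M<M'\le M$. Applying \eqref{B3} to $U^{(M)}$ and rescaling, the product of the $2k$ factors is $O(M^{1/2}\cD^{1/2})$ in $L^2$. By \eqref{B1}, the total contribution to $R_N$ is at most a constant times
\[
\sum_{M>2/\gamma}M^{-\frac12-s_c}\cD^{\frac12}\cdot M^{\frac12}\cD^{\frac12}\lesssim\cD.
\]

We may now replace $F(U)$ by $F(U_{\le2/\gamma})$. Then $r_{\le\gamma}$, $\mu$ and $\nu$ become finite sums of expressions $\im T_\sigma[U]$ with $\sigma$ real, smooth and compactly supported.

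\textbf{The energy error.} The symbol of $h$ vanishes unless some frequency has modulus at least $\frac1{2k+1}$, while the output frequency of $r_{\le\gamma}$ is at most $2\gamma$. So \eqref{supp} holds for both terms of $r_{\le\gamma}$. The term $\overline{F(v)}h$ has degree $4k+2$ and is covered by Lemma \ref{symb}(a).

For the other term we substitute $U=a+f$. The linearization of $F$ at $a$ has constant coefficients and $m$ is even, so $h$ has no part of degree less than two in $f$. As $v_x$ is linear in $f$, the product $\bar v_xh_x$ has no quadratic part. Hence Lemma \ref{symb}(b) applies.

\textbf{The mass and momentum errors.} The terms of $\mu$ and $\nu$ have degree $2k+2$, $4k+2$ or $6k+2$. Every term of $w$ and of $G$ has spectrum away from $0$, so Lemma \ref{symb}(a) covers the last two degrees.

The part of degree $2k+2$ is obtained by replacing $w$ by $\chi(D)U$ and $G$ by its part $G'$ of degree $2k+1$. The output frequency is at most $\frac14$ and the frequency of $\chi(D)U$ is at least $\frac12$, so \eqref{supp} holds.

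Again substitute $U=a+f$. In \eqref{G}, the term $V\chi(D)\bar U$ cancels the part of $\chi(D)F(U)$ that is linear in $\bar f$. The other terms of $G'$ contain both $b$ and a derivative of $U_{\le\gamma}$, so they are at least quadratic in $f$. The linear part of $G'$ is therefore
\[
(k+1)|a|^{2k}\chi(D)f,
\]
which is a real constant multiple of $\chi(D)U$. For such a pair both expressions in \eqref{munu} vanish. So Lemma \ref{symb}(b) applies, and the proof of Proposition \ref{key} is complete.

\section{Proof of Theorem \ref{main}}

Let $c$ be as in Proposition \ref{key} and define $A$ by
\[
A^2=32(6q+2)\log(1/c).
\]

\subsection{A priori bounds}

\begin{proposition}\label{apriori}
If $u_0\in H^\infty$, then the global solution of \eqref{nls} satisfies $\|u\|_X\le C(\|u_0\|_\cH)$.
\end{proposition}
\begin{proof}
By time reversal it suffices to work on $[0,T]$, with bounds independent of $T$. Let $N_0$ be a dyadic number that is large in terms of $k$ and $\|u_0\|_\cH$. We make the bootstrap assumption
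\begin{equation}\label{boot}
\epsilon_N\le\omega(N)^{-1}\qquad\text{for all }N\ge N_0.
\end{equation}
By \eqref{data}, this holds at $T=0$ with an extra factor $\frac12$. As $u\in C_tH^1$, the quantity $\sup_{N\ge N_0}\omega(N)\epsilon_N$ is continuous in $T$. So \eqref{boot} holds for all $T$ provided that we can improve it by a factor $\frac12$.

\textbf{Iteration.} Fix $N\ge N_0$ and write $\eta=\omega(N)^{-1}$ and $S_N=\|u^{(N)}\|_{L^q}^q$. By \eqref{boot} and \eqref{down}, for $M\ge\eta^{1/8}N$ we have
\[
\cE_M\le C\eta^{3/4}\log N\le\eta^{2/3}.
\]
Proposition \ref{key} then gives
\begin{equation}\label{rec}
R_M^*\le\eta^{5/4}+\eta^{1/2}R^*_{cM}\qquad\text{whenever }cM\ge\eta^{1/8}N.
\end{equation}

Let $n$ be the largest integer with $c^{n+1}\ge\eta^{1/8}$ and put $N_1=c^nN$. Lemma \ref{crude} and \eqref{scal} give $R^*_{cN_1}\le R^*_{N_1}+CS_N$. Since $R^*_{N_1}$ is finite, \eqref{rec} implies $R^*_{N_1}\le2\eta^{5/4}+S_N$. We now apply \eqref{rec} with $M=c^2N,\dots,c^{n-1}N$ and obtain
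\[
R^*_{c^2N}\le4\eta^{5/4}+\eta^{(n-2)/2}S_N.
\]
For large $N_0$ we have $n-2\ge\frac{\log(1/\eta)}{16\log(1/c)}$. As $\log^2(1/\eta)=A^2\log N$, the choice of $A$ gives
\begin{equation}\label{gain}
R^*_{c^2N}\le4\omega(N)^{-5/4}+N^{-6q-2}S_N.
\end{equation}

\textbf{The low frequencies.} Now take $N=N_0$, $U=u^{(N_0)}$ and $S=S_{N_0}$. By Proposition \ref{key} at the scales $MN_0$ with $M>\gamma$, and by \eqref{scal},
\[
J:=\|U_{>\gamma}\|_{L^q}\lesssim\sum_{M>\gamma}M^{-\theta/q}\big(1+R^*_{c^2N_0}\big)^{1/q}.
\]
So \eqref{gain} gives $J^q\lesssim1+N_0^{-6q-2}S$.

We apply Lemma \ref{mor} to $w_1=w_2=v$, with $\beta=1$ and $G_i=h$. Conservation of mass and \eqref{scal} allow us to take $a\lesssim N_0$. Lemma \ref{crude} allows us to take $B\lesssim S^{1-1/q}J$. If $d=1$ we also use \eqref{GN} and $\|v\|_{L^\infty}\lesssim1$. In both dimensions we get
\[
S\lesssim\|v\|_{L^q}^q+J^q\lesssim N_0^8+N_0^6S^{1-1/q}J+J^q.
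\]
By Young's inequality,
\[
S\lesssim N_0^{6q}(1+J^q)\lesssim N_0^{6q}+N_0^{-2}S.
\]
As $S$ is finite, we conclude that $S\lesssim N_0^{6q}$.

\textbf{Closing the bootstrap.} For $N\ge N_0$, \eqref{scal} now gives $S_N\lesssim N^{6q+1}$. By \eqref{gain},
\begin{equation}\label{Rfinal}
R^*_{c^2N}\lesssim\omega(N)^{-5/4}.
\end{equation}
Using \eqref{elaw} and \eqref{data}, for large $N_0$ we obtain
\[
\epsilon_N\le C(\|u_0\|_\cH)\,\omega(N)^{-2}+C\omega(N)^{-5/4}\le\tfrac12\omega(N)^{-1}.
\]
Thus \eqref{boot} and its consequences hold for every $T$.

Finally, Proposition \ref{key} and \eqref{Rfinal} give $\|(u^{(N)})_1\|_{L^q}^q\lesssim\omega(N)^{-1}$ for $N\ge N_0$. Since $(d+2)k\ge q$, we may interpolate with the $L^\infty$ bound in \eqref{basic}. The $X$ norm is scale invariant, so
\[
\|u\|_X\le\|u_{\le N_0}\|_X+\sum_{N>N_0}\|u_N\|_X\lesssim S^{\frac1{(d+2)k}}+\sum_{N>N_0}\omega(N)^{-\frac1{(d+2)k}}.
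\]
The dyadic sum converges, and $S\lesssim N_0^{6q}$.
\end{proof}

\subsection{Well-posedness and scattering}

Let $u_0\in\cH$ and let $u^n$ be the global smooth solution with data $(u_0)_{\le2^n}$. By Proposition \ref{apriori}, the $u^n$ are bounded in $X$. By Lemma \ref{stab}, they converge in $Y$ to some $u\in C_tL^2_x$. Fatou's lemma gives $\|u\|_X\le C(\|u_0\|_\cH)$, and we may pass to the limit in the Duhamel formula. Lemma \ref{stab} also gives uniqueness, Lipschitz dependence in $L^2_x$ on bounded subsets of $\cH$, and scattering in $L^2_x$.

The translate $u^y$ is again a solution, so Lemma \ref{stab} yields
\begin{equation}\label{trans}
\sup_t\|u^y(t)-u(t)\|_{L^2_x}\le C(\|u_0\|_\cH)\,\|u_0^y-u_0\|_{L^2_x}.
\end{equation}
By \eqref{diff}, this proves the bound in $L^\infty_t\cH$. It also provides a dominating function for the integral in \eqref{diff}. Continuity in time and convergence of $e^{-it\Delta}u(t)$ therefore pass from $L^2_x$ to $\cH$.

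If a sequence of data converges in $\cH$, then the right-hand sides of \eqref{trans} converge in the weighted space $L^2(dy)$ appearing in \eqref{diff}. The generalized dominated convergence theorem then shows that the solutions converge in $L^\infty_t\cH$.

For $s_c<s<1$ we have $H^s\subset\cH$, and the same argument applies with the weight $|y|^{-d-2s}$. This proves Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{B} J. Bourgain, \emph{Scattering in the energy space and below for 3D NLS}, J. Anal. Math. \textbf{75} (1998).

\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14} (1990).

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{62} (2009).

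\bibitem{CHVZ} J. Colliander, J. Holmer, M. Visan and X. Zhang, \emph{Global existence and scattering for rough solutions to generalized nonlinear Schr\"odinger equations on $\R$}, Commun. Pure Appl. Anal. \textbf{7} (2008).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem{D1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, cubic nonlinear Schr\"odinger equation when $n=3$ via a linear-nonlinear decomposition}, Discrete Contin. Dyn. Syst. \textbf{33} (2013).

\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for nonlinear Schr\"odinger equations with algebraic nonlinearity when $d=2,3$ and $u_0$ is radial}, Camb. J. Math. \textbf{7} (2019).

\bibitem{GV} J. Ginibre and G. Velo, \emph{Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations}, J. Math. Pures Appl. \textbf{64} (1985).

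\bibitem{HG} B. Harrop-Griffiths, \emph{Large data local well-posedness for a class of KdV-type equations}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi \textbf{11} (2023).

\bibitem{KM} C. Kenig and F. Merle, \emph{Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem{Mz} S. Mizohata, \emph{On the Cauchy problem}, Academic Press, 1985.

\bibitem{N} K. Nakanishi, \emph{Energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. \textbf{169} (1999).

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. \textbf{38} (1985).

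\bibitem{Su} Q. Su, \emph{Global well-posedness and scattering for the defocusing, cubic NLS in $\R^3$}, Math. Res. Lett. \textbf{19} (2012).

\bibitem{P} \emph{Global well-posedness and scattering for defocusing nonlinear Schr\"odinger equations on $\R^2$ at almost critical regularity}, preprint, arXiv:2612.17276 (2026).

\end{thebibliography}

\end{document}
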